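\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Gb}{\overline{\mathcal G}}
\newcommand{\SO}{\mathrm{SO}^\circ}

\title[A dimension threshold for harmonic measures]{A dimension threshold for harmonic measures on boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

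\begin{abstract}
We show that a diffusion must live on a space of large dimension if its harmonic measure is to be a conformal measure.
Let $\Gamma$ be a Zariski dense convex cocompact group of isometries of $\mathbb H^k$, acting freely and cocompactly on a manifold of dimension $n<k$.
Then the harmonic measure of every invariant elliptic diffusion on this manifold has Hausdorff dimension smaller than the critical exponent of $\Gamma$, except possibly for finitely many values of the exponent when $n=k-1$.
The threshold is sharp, and an exception does occur.

For Anosov subgroups of simple Lie groups, the obstruction is the Gelfand--Kirillov dimension of a highest weight module.
As a consequence, on a strictly convex projective manifold homotopy equivalent to a hyperbolic one, harmonic and Patterson--Sullivan measures are mutually singular unless the projective structure is hyperbolic.
All these results come from a Weyl-type bound on the Na\"im kernel, valid for every hyperbolic group.
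\end{abstract}

\maketitle

\section{Introduction}

The boundary of a group with negative curvature carries harmonic measures, which come from random processes, and conformal measures, which come from geometry.
For relatively hyperbolic groups, Dussaule and Yang \cite{DY} proved that the dimension of a harmonic measure is proportional to the ratio $h/l$ of entropy and drift, while the dimension of the boundary is proportional to the growth rate $v$.
The question behind such formulas is when the two dimensions agree.
For hyperbolic groups, this happens exactly when the two measures are equivalent \cite{BHM}. For word metrics and finitely supported admissible walks, it forces the group to be virtually free \cite{GMM}.

The basic example of equality is the Brownian motion on $\mathbb H^k$, whose harmonic measure is the Lebesgue measure.
The singularity conjecture \cite{KL} predicts that a finitely supported random walk on a lattice cannot imitate it.
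The cocompact case was recently settled for $k=2$ by B\'enard \cite{Benard} and by Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bogachev} then treated cocompact Kleinian groups and further hyperbolic lattices.
These results concern finitely many possible steps, and the argument of \cite{KT} rests on this finiteness: modulo a cyclic group, only finitely many points lie near a closed geodesic.
They say nothing about diffusions, which have infinitely many degrees of freedom in each bounded region.

This paper shows that the singularity is a matter of dimension rather than of discreteness.
To a conformal measure of algebraic origin we attach an integer, and we prove that a process whose dimension is too small compared with this integer cannot produce that measure.
Random walks are the one-dimensional case.

\subsection{Convex cocompact groups}
Let $\Gamma$ be a non-elementary hyperbolic group.
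A \textit{$\Gamma$-process of dimension $n$} is a Markov process, with state space $X$ and generator $L$, of one of the following two kinds.
\begin{enumerate}
\item[(D)] $X$ is a connected smooth manifold of dimension $n\ge 2$ on which $\Gamma$ acts freely, properly and cocompactly, and $L=\Delta+Y$. Here $\Delta$ is the Laplacian of an invariant smooth Riemannian metric and $Y$ is an invariant smooth vector field.
\item[(W)] $X=\Gamma$ and $Lu(x)=\sum_g\mu(g)(u(xg)-u(x))$, where $\mu$ is a probability measure whose support is finite and generates $\Gamma$ as a semigroup. In this case we set $n=1$.
\end{enumerate}
The process started at a basepoint converges almost surely to the Gromov boundary $\partial\Gamma$. The law $\nu$ of its limit is the \textit{harmonic measure}.
We do not ask $X$ to be simply connected, so processes exist in every dimension.
For example, $X$ may be the preimage in $\mathbb H^3$ of a Heegaard surface of a closed hyperbolic $3$-manifold.

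Suppose that $\Gamma<\SO(k,1)$ is convex cocompact.
Then $\partial\Gamma$ is the limit set in $\mathbb S^{k-1}$.
Its Hausdorff dimension, as well as that of the Patterson--Sullivan measure, is the critical exponent $\delta$, see \cite{Sullivan}.
We call $\delta$ \textit{exceptional} if $\frac{k-3}{2}-\delta$ is a non-negative integer.
This never happens for $k\le 3$ or for lattices.

\begin{theorem}\label{mainthm1}
Let $k\ge2$ and let $\Gamma<\SO(k,1)$ be convex cocompact and Zariski dense.
Consider a $\Gamma$-process of dimension $n<k$. If $\delta$ is exceptional, assume that $n<k-1$.
Then $\nu$ is singular with respect to the Patterson--Sullivan measure, and
$$Hdim(\nu)<\delta.$$
\end{theorem}

The Brownian motion on $\mathbb H^k\times\mathbb T^{n-k}$ shows that the threshold is the right one.

\begin{cor}\label{corlattice}
Let $\Gamma$ be a torsion-free cocompact lattice in $\SO(k,1)$.
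There exists a $\Gamma$-process of dimension $n$ whose harmonic measure is not singular with respect to the Lebesgue measure if and only if $n\ge k$.
\end{cor}

The proviso on $\delta$ cannot be removed either.
When $\delta=\frac{k-3}2$, the Brownian motion of Nayatani's metric \cite{Nayatani} on the domain of discontinuity is a process of dimension $k-1$ whose harmonic measure lies in the Patterson--Sullivan class, see Proposition~\ref{propNayatani}.

\begin{remark}
For $n=1$, Theorem~\ref{mainthm1} contains the singularity conjecture for cocompact real hyperbolic lattices in every dimension.
For $n=2$ and $k=3$, one can take for $X$ the domain of discontinuity of a non-Fuchsian Schottky group. One then gets the dimension drop for the classical harmonic measure of this planar domain.
\end{remark}

\subsection{Anosov groups}
Given a function $D:\Gamma\to\mathbb R$, we say that a probability measure $\sigma$ on $\partial\Gamma$ is \textit{$D$-conformal} if, for every $R$, there is $C$ such that
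\begin{equation}\label{eqconformal}
C^{-1}e^{-D(g)}\sigma(E)\le\sigma(gE)\le Ce^{-D(g)}\sigma(E)
\end{equation}
for all $g\in\Gamma$ and all Borel sets $E\subset\{\eta:(g^{-1}|\eta)\le R\}$. Here $(\cdot|\cdot)$ is the Gromov product.

Let $G$ be a connected non-compact simple linear Lie group with Cartan projection $\kappa:G\to\mathfrak a^+$.
Let $\theta$ be a non-empty set of simple restricted roots and let $\Gamma<G$ be $\theta$-Anosov.
Let $\varphi$ be a real linear combination of the fundamental weights indexed by $\theta$.
By a \textit{Patterson--Sullivan measure for $\varphi$} we mean a $\varphi\circ\kappa$-conformal measure.
This includes the usual Patterson--Sullivan measures supported on the limit set.
Kim and Zimmer \cite{KZ} conjecture that such measures are singular with respect to the harmonic measures of finitely supported walks.

To $\varphi$ we attach in Section~\ref{SSmodule} a $\mathfrak g_{\mathbb C}$-module $M_\varphi$ of highest weight $-\varphi$. We write $\Dim(\varphi)$ for its Gelfand--Kirillov dimension.
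To $\Gamma$ we attach the infimum $p(\Gamma)$ of all $q\ge1$ for which some continuous function on $\Gamma\cup\partial\Gamma$, non-constant on $\partial\Gamma$, has its gradient in $\ell^q$.
This exponent is studied in \cite{BK}. It is at most the maximum of $1$ and the Ahlfors regular conformal dimension of $\partial\Gamma$, see \cite{BP}.

\begin{theorem}\label{mainthm2}
Let $\Gamma<G$ be $\theta$-Anosov and Zariski dense.
Suppose that the harmonic measure of a $\Gamma$-process of dimension $n$ is not singular with respect to a Patterson--Sullivan measure for $\varphi$.
Then
$$\max\{n,p(\Gamma)\}\ \ge\ \Dim(\varphi)+1\ \ge\ h^\vee,$$
where $h^\vee$ is the dual Coxeter number of a simple ideal of $\mathfrak g_{\mathbb C}$.
\end{theorem}

Recall that $h^\vee=d$ for $\mathrm{SL}_d(\mathbb R)$, and that $h^\vee=k-1$ for $\SO(k,1)$ with $k\ge4$.
In Nayatani's example, both inequalities are equalities.

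\subsection{Convex projective manifolds}
A question of Katok, Ledrappier and Sullivan asks whether a closed negatively curved manifold must be locally symmetric when its harmonic and Patterson--Sullivan measures are equivalent.
The answer is positive for surfaces \cite{Ledrappier}. We refer to \cite{Fox} for a recent account.
Theorem~\ref{mainthm2} gives a rigidity statement of this kind in Hilbert geometry, in every dimension and with no restriction on the diffusion.

\begin{theorem}\label{mainthm3}
Let $\Omega\subset\mathbb{RP}^k$, $k\ge 2$, be a properly and strictly convex domain, and let $M=\Gamma\backslash\Omega$ be a closed manifold, with $\Gamma<\mathrm{SL}_{k+1}(\mathbb R)$ torsion-free.
Assume that $p(\Gamma)<k+1$. This holds whenever $M$ is homotopy equivalent to a closed real hyperbolic manifold, hence always if $k\le3$.

If $\Omega$ is not an ellipsoid, then for every Riemannian metric and every vector field $Y$ on $M$, the harmonic measure of $\Delta+Y$ is singular with respect to the Patterson--Sullivan measure of the Hilbert metric and to the Lebesgue measure of $\partial\Omega$.
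\end{theorem}

We point out two things that the paper does not do.
It does not settle the Riemannian question above, in which the conformal measure has no algebraic description.
It also gives nothing for lattices in the other rank one groups, for which $p(\Gamma)$ is too large.

\subsection*{Overview and organisation of the paper}
Section~\ref{PrelimSection} collects facts on Green functions and Anosov groups.
In Section~\ref{CrossSection}, we show that non-singular measures have the same cross ratio.
Results of this type are well known, see \cite{Otal}, \cite{BHM}, \cite{KZ}. We include short proofs that cover non-symmetric diffusions.

Section~\ref{WeylSection} is the core of the paper.
Let $\Theta$ be the Na\"im kernel of the process, and let $\gamma\in\Gamma$ have infinite order, with repelling and attracting points $\gamma_-$ and $\gamma_+$. Set
\begin{equation}\label{eqB}
B(\xi,\eta)=\frac{\Theta(\xi,\eta)\,\Theta(\gamma_-,\gamma_+)}{\Theta(\xi,\gamma_+)\,\Theta(\gamma_-,\eta)}.
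\end{equation}
We say that $B$ \textit{has an expansion} if there are a bounded set $\Sigma\subset\mathbb C\setminus\{0\}$, accumulating at most at $0$, and functions $B_z$, $z\in\Sigma$, with the following property. For all $\xi\ne\gamma_+$ and $\eta\ne\gamma_-$, and all $j$ large enough depending on $\xi$ and $\eta$,
\begin{equation}\label{eqexpansion}
B(\xi,\gamma^j\eta)=\sum_{z\in\Sigma}z^jB_z(\xi,\eta),
\end{equation}
and the series converges absolutely.
The rank of $B_z$ is the supremum of the ranks of the finite matrices $(B_z(\xi_a,\eta_b))$.

\begin{theorem}\label{mainthmWeyl}
Let $\Gamma$ be any non-elementary hyperbolic group, and consider a $\Gamma$-process of dimension $n$.
Let $q>n$. Suppose that some continuous function on $\Gamma\cup\partial\Gamma$ with gradient in $\ell^q$ takes different values at $\gamma_-$ and $\gamma_+$.
If $B$ has an expansion, then as $N\to\infty$,
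$$\sum_{|z|\ge e^{-N}}\rank B_z=O(N^{q-1}).$$
\end{theorem}

The idea of comparing the Na\"im kernel with an explicit kernel by cutting the space is taken from \cite{KT}, and twisting by complex characters appears in \cite{Benard}.
Our cuts are not cocompact, and no finite rank is available.
Instead, we use Floquet theory \cite{Kuchment} on $\langle\gamma\rangle\backslash X$ to turn each logarithm of each $z$ into an eigenvalue of a single operator.
An $\ell^q$-cohomology class places this operator in the Schatten class $S_q$, much as in the quantized calculus of Connes and Sullivan \cite[Chapter~IV]{Connes}.
Weyl's inequality then bounds the number of eigenvalues.

In Section~\ref{AnosovSection}, we compute the expansion for a Patterson--Sullivan measure and prove Theorems~\ref{mainthm2} and~\ref{mainthm3}.
Section~\ref{KleinianSection} deals with Theorem~\ref{mainthm1} and its sharpness.

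\section{Preliminaries}\label{PrelimSection}

\subsection{Hyperbolic groups and conformal measures}
We fix a finite symmetric generating set $S$ of $\Gamma$ and write $|g|$ for the word length.
A function $F$ on $\Gamma$ has gradient in $\ell^q$ if $\sum_{g\in\Gamma}\sum_{s\in S}|F(gs)-F(g)|^q<\infty$.
The action on $\overline\Gamma=\Gamma\cup\partial\Gamma$ has the convergence property: if $g_i\to\eta$ and $g_i^{-1}\to\xi$, then $g_ix\to\eta$ locally uniformly for $x\in\overline\Gamma\setminus\{\xi\}$.
Every pair $(\xi,\eta)$ of boundary points arises from such a sequence.

The \textit{shadow} of $g$ is $\Pi(g,R)=g\{\eta\in\partial\Gamma:(g^{-1}|\eta)\le R\}$.
For large $R$, the shadows with $|g|=j$ cover $\partial\Gamma$ with multiplicity bounded independently of $j$.
If $(g_j)$ is a geodesic ray from $1$ to $\xi$, then $\Pi(g_j,R)$ is comparable to the ball of radius $\lambda^j$ around $\xi$ in a visual metric of parameter $\lambda<1$.

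\begin{lem}\label{lemshadow}
Let $\sigma$ be $D$-conformal. For each large $R$ we have $\sigma(\Pi(g,R))\asymp e^{-D(g)}$, and $\sigma$ is doubling.
Moreover, $e^{-D(gh)}\le Ce^{-D(g)}e^{-D(h)}$ whenever $|gh|=|g|+|h|$.
\end{lem}

\begin{proof}
By (\ref{eqconformal}), each $g$ changes $\sigma$ by a bounded factor. So $\sigma$ has full support.
The complement of $g^{-1}\Pi(g,R)$ has uniformly small diameter when $R$ is large, so its measure is bounded away from $1$.
The first assertion now follows from (\ref{eqconformal}), and doubling follows by applying it with two values of $R$.
If $|gh|=|g|+|h|$, then $\Pi(gh,R)\subset\Pi(g,R')\cap g\Pi(h,R')$ for some $R'$ depending only on $R$. This gives the last assertion.
\end{proof}

\subsection{The Green function and the Na\"im kernel}
Fix a $\Gamma$-process and a basepoint $o\in X$.
The space $X$ is quasi-isometric to $\Gamma$, and we set $\overline X=X\cup\partial\Gamma$.

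In case (D), all integrals are taken with respect to the lift of the stationary measure of the diffusion on $\Gamma\backslash X$, which has a smooth positive density.
With the corresponding divergence, $L=\dv\nabla+Z$ and $L^*=\dv\nabla-Z$, where $Z$ is an invariant vector field with $\dv Z=0$.
In case (W), we use the counting measure, we set $|\nabla u|^2(x)=\frac12\sum_g\mu(g)|u(xg)-u(x)|^2$, and $H^1$ stands for $\ell^2$.
Since $\Gamma$ is non-amenable, the theorems of Kesten and Brooks \cite{Brooks} give $c>0$ such that
\begin{equation}\label{eqgap}
\re\int(-Lu)\bar u=\int|\nabla u|^2\ge c\int|u|^2,\qquad u\in H^1(X).
\end{equation}
Thus $-L$ has a bounded inverse $\Gr:L^2(X)\to H^1(X)$, whose kernel is the Green function $\Gr(x,y)$.
We set $\Gb(x,y)=\min\{1,\Gr(x,y)\}$.

If $u=\Gr(\cdot,y)$ or $u=\Gr(x,\cdot)$, then the Harnack inequality and interior estimates give $|\nabla u|\le Cu$ outside a fixed ball around the pole.
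Outside this ball, $\Gr(\cdot,o)$ is comparable to the image under $\Gr$ of a bump function. Hence it is bounded there, and $\Gb(\cdot,o)\in L^2(X)$. The same holds for $\Gr(o,\cdot)$.

\begin{theorem}[Ancona {\cite[Chapter~V]{Ancona}}]\label{thmAncona}
For every $R$, we have $\Gb(x,y)\asymp\Gb(x,o)\,\Gb(o,y)$ when $(x|y)_o\le R$.
For $\xi,\eta\in\partial\Gamma$, the limits
$$K(w,\eta)=\lim_{y\to\eta}\frac{\Gr(w,y)}{\Gr(o,y)},\qquad K^*(w,\xi)=\lim_{x\to\xi}\frac{\Gr(x,w)}{\Gr(x,o)}$$
exist locally uniformly in $w$.
The process started at $w$ converges almost surely to $\partial\Gamma$, and its limit has law $K(w,\cdot)\,\nu$.
\end{theorem}

Set $A(g)=-\log\Gb(o,go)$.
We have $\nu(gE)=\int_EK(g^{-1}o,\eta)\,d\nu(\eta)$, and $K(g^{-1}o,\eta)\asymp\Gb(g^{-1}o,o)$ when $(g^{-1}|\eta)\le R$.
Therefore $\nu$ is $A$-conformal.

In case (D), fix a smooth compactly supported $\beta\ge0$ with $\sum_g\beta\circ g^{-1}=1$.
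The \textit{extension} to $X$ of a function $F$ on $\Gamma$ is $\sum_gF(g)\,\beta\circ g^{-1}$. In case (W), it is $F$ itself.

Let $\xi_0\ne\eta_0$ be boundary points.
Extending an indicator function, we obtain a \textit{cutoff} $\chi:X\to[0,1]$ with bounded derivatives, equal to $0$ near $\xi_0$ and to $1$ near $\eta_0$.
The commutators $[L,\chi]$ and $[L^*,\chi]$ take their values in functions supported in a set $W$ whose closure in $\overline X$ avoids $\xi_0$ and $\eta_0$.
Choose open neighborhoods $U_-\ni\xi_0$ and $U_+\ni\eta_0$ in $\overline X$, with closures disjoint from each other and from $\overline W$, on which $\chi$ equals $0$ and $1$ respectively.
For $x\in U_-\cap X$ and $y\in U_+\cap X$ far from $o$, put
$$u_y=\frac{\Gr(\cdot,y)}{\Gr(o,y)},\qquad u_x^*=\frac{\Gr(x,\cdot)}{\Gr(x,o)},\qquad f_y=[L,\chi]u_y,\qquad f_x^*=-[L^*,\chi]u_x^*.$$
The functions $(1-\chi)u_y$ and $\chi u_x^*$ lie in $H^1(X)$. Applying $-L$ and $-L^*$ to them, we find
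\begin{equation}\label{eqsources}
(1-\chi)u_y=\Gr f_y,\qquad \chi u_x^*=\Gr^*f_x^*.
\end{equation}

\begin{lem}\label{lemNaim}
As $x\to\xi\in U_-\cap\partial\Gamma$ and $y\to\eta\in U_+\cap\partial\Gamma$, the functions $f_x^*$ and $f_y$ converge in $L^2$ to functions $f_\xi^*$ and $f_\eta$ supported in $W$.
Moreover, for all $\xi\ne\eta$, the Na\"im kernel
$$\Theta(\xi,\eta)=\lim_{(x,y)\to(\xi,\eta)}\frac{\Gr(x,y)}{\Gr(x,o)\,\Gr(o,y)}$$
exists and is positive.
\end{lem}

\begin{proof}
The products $(w|y)_o$ are bounded for $w\in W$ and $y\in U_+$.
So $|f_y|\le Cu_y\le C'\,\Gb(\cdot,o)$ on $W$, by Theorem~\ref{thmAncona}.
Also, $u_y\to K(\cdot,\eta)$ locally uniformly, together with its gradient.
By dominated convergence, $f_y$ converges in $L^2$.
The same argument applies to $f_x^*$ and to the restriction of $u_x^*$ to $W$.
By (\ref{eqsources}), the quotient defining $\Theta$ equals $\int u_x^*f_y$, so it converges. The limit is positive by Theorem~\ref{thmAncona}.
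\end{proof}

The \textit{cross ratio} of $\Theta$ is $\Theta(\xi,\eta)\Theta(\xi',\eta')/\Theta(\xi,\eta')\Theta(\xi',\eta)$.
It is the limit of the same expression in $\Gr$, so it is $\Gamma$-invariant.

\subsection{Anosov groups}\label{SSAnosov}
Let $P^+$ and $P^-$ be the opposite parabolic subgroups of $G$ defined by $\theta$, with unipotent radicals $N^+$ and $N^-$.
For $\alpha\in\theta$, there is a proximal irreducible representation $V_\alpha$ of $G$ whose highest restricted weight $\omega_\alpha$ is a positive multiple of the fundamental weight of $\alpha$.
For a suitable Euclidean norm, $\log\|g\|_{V_\alpha}=\omega_\alpha(\kappa(g))$.
There are a vector $e_\alpha$ fixed by $N^+$ and a linear form $e_\alpha^*$ fixed by $N^-$, with $e_\alpha^*(e_\alpha)=1$, whose lines are preserved by $P^+$ and $P^-$ respectively.
We write $\varphi=\sum_{\alpha\in\theta}c_\alpha\omega_\alpha$ and
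$$D(g)=\varphi(\kappa(g))=\sum_{\alpha\in\theta}c_\alpha\log\|g\|_{V_\alpha}.$$

A finitely generated group $\Gamma<G$ is \textit{$\theta$-Anosov} if $\alpha(\kappa(g))\ge c|g|-C$ for all $\alpha\in\theta$ and $g\in\Gamma$, for some $c,C>0$.
We use the following properties, see \cite{GGKW}, \cite{BPS}.
The group $\Gamma$ is hyperbolic, and there are equivariant continuous injections $\zeta^\pm:\partial\Gamma\to G/P^\pm$ such that $\zeta^-(\xi)$ and $\zeta^+(\eta)$ are transverse when $\xi\ne\eta$.
Let $v^\alpha_\eta\in V_\alpha$ and $\ell^\alpha_\xi\in V_\alpha^*$ be the unit vector and the unit form determined, up to sign, by $\zeta^+(\eta)$ and $\zeta^-(\xi)$.
If $g_i\to\eta$ and $g_i^{-1}\to\xi$, then every limit of $g_i/\|g_i\|$ in $\mathrm{End}(V_\alpha)$ is $\pm v_\eta^\alpha\otimes\ell_\xi^\alpha$.
It follows that for $\xi\ne\eta$,
\begin{equation}\label{eqTheta0}
\Theta_\varphi(\xi,\eta):=\lim_{(x,y)\to(\xi,\eta)}e^{D(x^{-1})+D(y)-D(x^{-1}y)}=\prod_{\alpha\in\theta}|\ell^\alpha_\xi(v^\alpha_\eta)|^{-c_\alpha}.
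\end{equation}
By compactness, it also follows that $\|gv_\eta^\alpha\|\asymp\|g\|_{V_\alpha}$ when $(g^{-1}|\eta)\le R$.
Hence any probability measure for which the Jacobian of $g$ at $\eta$ is $\prod_\alpha\|gv^\alpha_\eta\|^{-c_\alpha}$ is $D$-conformal. These are the usual Patterson--Sullivan measures.

An element of $G$ is \textit{loxodromic} if it is conjugate to $ma$, where $\log a$ lies in the interior of $\mathfrak a^+$ and $m$ lies in the centralizer of $\mathfrak a$ in the maximal compact subgroup.
If $\Gamma$ is Zariski dense, then the pairs $(\gamma_-,\gamma_+)$ of fixed points of its loxodromic elements are dense in $\partial\Gamma\times\partial\Gamma$, by Benoist \cite[Section~3.6]{Benoist97}.

\subsection{Schatten classes}
A compact operator between Hilbert spaces belongs to $S_q$ if its singular values belong to $\ell^q$.
This class is stable under sums, transposition and composition with bounded operators.
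Weyl's inequality states that the non-zero eigenvalues of $T\in S_q$, repeated according to their algebraic multiplicity, satisfy
\begin{equation}\label{eqWeyl}
\sum_i|\lambda_i(T)|^q\le\|T\|_{S_q}^q,
\end{equation}
see \cite[Chapter~1]{Simon}.
We need two examples.
If $\mathcal D$ is a compact smooth domain of dimension $n$, then the $i$-th singular value of the inclusion $H^1(\mathcal D)\to L^2(\mathcal D)$ is $O(i^{-1/n})$. So this inclusion is in $S_q$ for $q>n$.
The Volterra operator $Vf(t)=\int_0^tf$ on $L^2[0,1]$ is in $S_q$ for $q>1$.

\section{From measures to cross ratios}\label{CrossSection}

In this section, $\nu$ is the harmonic measure of a $\Gamma$-process and $\sigma$ is a $D$-conformal measure.

\begin{prop}\label{propdichotomy}
If $\nu$ and $\sigma$ are not singular, then $A-D$ is bounded.
If they are singular, then there is $\epsilon>0$ with the following property: for $\nu$-almost every $\xi$ and every geodesic ray $(g_j)$ from $1$ to $\xi$, we have $A(g_j)\le D(g_j)-\epsilon j$ for large $j$.
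\end{prop}

\begin{proof}
Suppose that the measures are not singular.
Since $\sigma$ is doubling, the Lebesgue differentiation theorem gives $\xi$ and $t>0$ such that $|\nu-t\sigma|(\mathcal B)=o(\sigma(\mathcal B))$ as the balls $\mathcal B$ centered at $\xi$ shrink.
Let $(g_j)$ be a geodesic ray from $1$ to $\xi$.
By Lemma~\ref{lemshadow}, $|\nu-t\sigma|(\Pi(g_j,R))=o(e^{-D(g_j)})$ for every $R$, and so $A(g_j)-D(g_j)$ is bounded.

Pass to a subsequence along which $g_j^{-1}$ converges, and let $U\subset\partial\Gamma$ be a non-empty open set whose closure avoids the limit.
Then $g_jU\subset\Pi(g_j,R)$ for some $R$ and all large $j$. For $E\subset U$, we get
$$\nu(E)\asymp e^{D(g_j)}\nu(g_jE)=te^{D(g_j)}\sigma(g_jE)+o(1),\qquad e^{D(g_j)}\sigma(g_jE)\asymp\sigma(E).$$
Thus $\nu\asymp\sigma$ on $U$.
Finitely many translates of $U$ cover $\partial\Gamma$, so $\nu\asymp\sigma$ everywhere. By Lemma~\ref{lemshadow}, $A-D$ is bounded.

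Suppose now that the measures are singular, and set
$$Z_j=\sum_{|g|=j}e^{-(A(g)+D(g))/2}\asymp\sum_{|g|=j}\sqrt{\nu(\Pi(g,R))\,\sigma(\Pi(g,R))}.$$
Given $t>0$, choose two disjoint compact sets, one with $\nu$-measure and the other with $\sigma$-measure at least $1-t$.
For large $j$, each shadow misses one of them, so $Z_j\le C\sqrt t$ by the Cauchy--Schwarz inequality.
Hence $Z_j\to0$.
By Lemma~\ref{lemshadow}, $Z_{i+j}\le CZ_iZ_j$. So $Z_j=O(e^{-\epsilon j})$ for some $\epsilon>0$.
The sum of $e^{-A(g)}$ over the elements with $|g|=j$ and $A(g)>D(g)-\epsilon j$ is at most $e^{\epsilon j/2}Z_j$.
We conclude by applying the Borel--Cantelli lemma to their shadows.
\end{proof}

\begin{prop}\label{propcrossratio}
Let $\Gamma$ be $\theta$-Anosov and let $D=\varphi\circ\kappa$.
If $A-D$ is bounded, then $\Theta$ and $\Theta_\varphi$ have the same cross ratio.
\end{prop}

\begin{proof}
For $g\ne1$, set $H(g)=\log\Gr(o,go)+D(g)$. This function is bounded.
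By Lemma~\ref{lemNaim} and (\ref{eqTheta0}), the quantity
$$e(x,y)=H(x^{-1}y)-H(x^{-1})-H(y)$$
tends to $e(\xi,\eta):=\log\Theta(\xi,\eta)-\log\Theta_\varphi(\xi,\eta)$ when $(x,y)\to(\xi,\eta)$ and $\xi\ne\eta$.

\begin{claim}
If $g_i^{-1}\to\xi$ and $g_i\to\eta\ne\xi$, then $H(g_i)\to-e(\xi,\eta)$.
\end{claim}

\begin{proof}[Proof of the claim]
By the convergence property, $g_i^N\to\eta$ as $i\to\infty$, uniformly in $N\ge1$.
So, given $\epsilon>0$, for large $i$ we have $|e(g_i^{-1},g_i^N)-e(\xi,\eta)|\le\epsilon$ for all $N\ge1$.
Now $H(g_i^{N+1})-H(g_i^N)=H(g_i)+e(g_i^{-1},g_i^N)$.
Averaging over $N$ and using that $H$ is bounded, we get $|H(g_i)+e(\xi,\eta)|\le\epsilon$.
\end{proof}

Let $\{\xi,\xi'\}$ be disjoint from $\{\eta,\eta'\}$.
Choose sequences with $a_i\to\eta$, $a_i^{-1}\to\xi'$, $b_i\to\eta'$ and $b_i^{-1}\to\xi$.
Then $a_ib_i\to\eta$ and $(a_ib_i)^{-1}\to\xi$.
Passing to the limit in $H(a_ib_i)=H(a_i)+H(b_i)+e(a_i^{-1},b_i)$ gives
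$$e(\xi,\eta)+e(\xi',\eta')=e(\xi',\eta)+e(\xi,\eta'),$$
which is the desired identity.
\end{proof}

\section{A Weyl bound for the Na\"im kernel: proof of Theorem~\ref{mainthmWeyl}}\label{WeylSection}

Throughout this section, $\gamma$ and $q>n$ are as in Theorem~\ref{mainthmWeyl}.
We write $X_\gamma=\langle\gamma\rangle\backslash X$, and we identify functions on $X_\gamma$ with $\gamma$-invariant functions on $X$.
A subset of $X$ or of $\Gamma$ is called a \textit{collar} if its closure avoids $\gamma_-$ and $\gamma_+$.
By the convergence property, a collar meets each $\langle\gamma\rangle$-orbit in a bounded number of points.

\subsection{The cross ratio as a matrix coefficient}
We first replace boundary points by square-integrable functions. We write $\gamma^jf=f\circ\gamma^{-j}$.

\begin{lem}\label{lemcoefficient}
There is $\tau>0$ with the following property.
Given $\xi_1,\dots,\xi_r\ne\gamma_+$ and $\eta_1,\dots,\eta_r\ne\gamma_-$, there are functions $f_a^*,f_b\in L^2(X)$, supported in a collar, such that for all large $j$ and all $1\le a,b\le r$,
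$$\int f_a^*\cdot\Gr(\gamma^jf_b)=\tau^jB(\xi_a,\gamma^j\eta_b).$$
\end{lem}

\begin{proof}
Take a cutoff $\chi$ between $\xi_0=\gamma_-$ and $\eta_0=\gamma_+$.
For large $j$, we have $\gamma^jW\subset U_+$ and $\gamma^{-j}U_-\subset U_-$.
For $x\in U_-$ and $y\in U_+$, the two identities (\ref{eqsources}) then give
$$\frac{\Gr(x,\gamma^jy)}{\Gr(x,o)\,\Gr(o,y)}=\frac{(\Gr f_y)(\gamma^{-j}x)}{\Gr(x,o)}=\int\chi u_x^*\cdot\gamma^jf_y=\int f_x^*\cdot\Gr(\gamma^jf_y).$$
Let $x\to\xi\in U_-$ and $y\to\eta\in U_+$. The limit of the left-hand side can be written in two ways, and Lemma~\ref{lemNaim} yields
$$\int f_\xi^*\cdot\Gr(\gamma^jf_\eta)=\Theta(\xi,\gamma^j\eta)\,K(\gamma^{-j}o,\eta)=\Theta(\gamma^{-j}\xi,\eta)\,K^*(\gamma^jo,\xi).$$
Since $\gamma$ fixes $\gamma_-$, we have $K^*(\gamma^jo,\gamma_-)=\tau^j$ with $\tau=K^*(\gamma o,\gamma_-)$.
Taking $\xi=\gamma_-$ shows that $K(\gamma^{-j}o,\eta)=\tau^j\,\Theta(\gamma_-,\eta)/\Theta(\gamma_-,\gamma^j\eta)$. Therefore
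$$\int f_\xi^*\cdot\Gr(\gamma^jf_\eta)=\tau^jB(\xi,\gamma^j\eta)\,\frac{\Theta(\xi,\gamma_+)\,\Theta(\gamma_-,\eta)}{\Theta(\gamma_-,\gamma_+)}.$$
After multiplying $f_\xi^*$ and $f_\eta$ by constants, this proves the lemma for points of $U_-$ and $U_+$.

In general, choose $i$ such that all $\gamma^{-i}\xi_a$ lie in $U_-$ and all $\gamma^i\eta_b$ lie in $U_+$.
By invariance of the cross ratio, $B(\xi_a,\gamma^j\eta_b)=B(\gamma^{-i}\xi_a,\gamma^{j-2i}\gamma^i\eta_b)$.
So it suffices to take the functions attached to these new points and to replace $f_b$ by $\tau^{2i}\gamma^{-2i}f_b$.
\end{proof}

\subsection{A height function}
\begin{lem}\label{lemheight}
There is a function $\psi:\Gamma\to\mathbb R$, bounded on every collar, such that $\psi(\gamma g)=\psi(g)+1$ and
$$\sum_{g\in\langle\gamma\rangle\backslash\Gamma}\ \sum_{s\in S}|\psi(gs)-\psi(g)|^q<\infty.$$
\end{lem}

\begin{proof}
Compose the function given in Theorem~\ref{mainthmWeyl} with a Lipschitz function. We obtain $F:\overline\Gamma\to[0,1]$ with gradient in $\ell^q$, equal to $0$ near $\gamma_-$ and to $1$ near $\gamma_+$. Set
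$$\psi(g)=\sum_{j\ge0}F(\gamma^{-j}g)-\sum_{j>0}\big(1-F(\gamma^jg)\big).$$
On a collar, only a bounded number of terms are non-zero. A telescoping sum gives $\psi(\gamma g)-\psi(g)=1$.
The gradient of $\psi$ is the sum of the $\langle\gamma\rangle$-translates of the gradient of $F$.
The latter is supported in a collar, so these translates have bounded overlap. The $\ell^q$ bound follows.
\end{proof}

We also denote by $\psi$ its extension to $X$. It is bounded on collars, has bounded gradient, and satisfies $\psi\circ\gamma=\psi+1$.
For $s\in\mathbb C$, the operator
$$L_s=e^{-s\psi}Le^{s\psi}$$
commutes with $\gamma$.
It defines an entire family of bounded operators from $\mathcal H=H^1(X_\gamma)$ to its dual $\mathcal H'$.

\begin{lem}\label{leminvertible}
For $t\in\mathbb R$, the operator $L_{it}:\mathcal H\to\mathcal H'$ is invertible.
\end{lem}

\begin{proof}
Let $u\in\mathcal H$ and $w=e^{it\psi}u$. The functions $|w|$ and $|\nabla w|$ are $\gamma$-invariant, and
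$$\re\int_{X_\gamma}(-L_{it}u)\bar u=\int_{X_\gamma}|\nabla w|^2.$$
Let $\rho$ be a bump function on $\mathbb R$. Apply (\ref{eqgap}) to $\rho(\psi/j)w$, divide by $j$, and let $j\to\infty$.
This shows that the right-hand side is at least $c\int_{X_\gamma}|u|^2$.
Since $\nabla\psi$ is bounded, it is then at least $c_t\|u\|_{\mathcal H}^2$ for some $c_t>0$. The Lax--Milgram lemma applies.
\end{proof}

\subsection{Linearization}
The next proposition is the only place where the dimension of the process is used.

\begin{prop}\label{proplinearization}
There are an operator $T\in S_q$ on some Hilbert space and entire operator-valued functions $E_0,E_1,E_2$ such that, whenever $I-sT$ is invertible, $L_s$ is invertible and
$$L_s^{-1}=E_0(s)+E_1(s)(I-sT)^{-1}E_2(s).$$
\end{prop}

\begin{proof}
We begin with case (D).
Let $\mathcal K$ be the space of square-integrable vector fields on $X_\gamma$, and define $J:\mathcal H\to\mathcal K$ by $Ju=u\nabla\psi$.

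\begin{claim}
The operator $J$ belongs to $S_q$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\mathcal D\subset X$ be a compact smooth domain whose translates cover $X$, and set $a_g=\sup_{g\mathcal D}|\nabla\psi|$.
By Lemma~\ref{lemheight} and the definition of the extension, $(a_g)\in\ell^q(\langle\gamma\rangle\backslash\Gamma)$.
The restriction map $\mathcal H\to\bigoplus_{g\in\langle\gamma\rangle\backslash\Gamma}H^1(g\mathcal D)$ is bounded, and
$$\|Ju\|^2\le\sum_{g\in\langle\gamma\rangle\backslash\Gamma}a_g^2\,\|u\|^2_{L^2(g\mathcal D)}.$$
So $J$ factors, by bounded maps, through $\bigoplus_ga_g\iota$, where $\iota$ is the inclusion $H^1(\mathcal D)\to L^2(\mathcal D)$.
Since $q>n$, we have $\sum_ga_g^q\|\iota\|_{S_q}^q<\infty$.
\end{proof}

Let $J^t:\mathcal K\to\mathcal H'$ be the transpose, so that $J^tw=\langle\nabla\psi,w\rangle$. Then
$$L_su=L_0u+s\big(\dv(Ju)+J^t\nabla u+\langle Z,Ju\rangle\big)+s^2J^tJu.$$
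Hence $L_0^{-1}L_s=I-sT_1-s^2T_2J$, where $T_1:\mathcal H\to\mathcal H$ and $T_2:\mathcal K\to\mathcal H$ belong to $S_q$. On $\mathcal H\oplus\mathcal K$, set
$$T=\begin{pmatrix}T_1&T_2\\J&0\end{pmatrix}.$$
By the Schur complement formula, $(I-sT_1-s^2T_2J)^{-1}$ is the upper left entry of $(I-sT)^{-1}$. This settles case (D).

In case (W), set $a(x,g)=\psi(xg)-\psi(x)$ for $x\in X_\gamma$ and $g\in\mathrm{supp}\,\mu$.
This family is in $\ell^q$, and
$$L_su(x)=L_0u(x)+\sum_g\mu(g)\big(e^{sa(x,g)}-1\big)u(xg).$$
The Volterra operator satisfies $e^z-1=z\int_0^1(I-zV)^{-1}\mathbf 1$.
Let $\mathcal K$ be the Hilbert sum of copies of $L^2[0,1]$ indexed by the pairs $(x,g)$. Define
$$T_0=\bigoplus a(x,g)V,\qquad (Ju)(x,g)=a(x,g)u(xg)\mathbf 1,\qquad (Qw)(x)=\sum_g\mu(g)\int_0^1w(x,g).$$
Then $T_0$ and $J$ belong to $S_q$, the operator $Q$ is bounded, and $L_s=L_0+sQ(I-sT_0)^{-1}J$.
With $Q'=-L_0^{-1}Q$ and $T=T_0+JQ'$, the Woodbury identity gives
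$$L_s^{-1}=\big(I+sQ'(I-sT)^{-1}J\big)L_0^{-1}.\qedhere$$
\end{proof}

\subsection{Completion of the proof}
We now assume that $B$ has an expansion (\ref{eqexpansion}).

\begin{prop}\label{propeigenvalues}
Let $z\in\Sigma$ with $B_z\ne0$, and let $s_0$ be any solution of $e^{-s_0}=\tau z$.
Then $s_0\ne0$, and $1/s_0$ is an eigenvalue of $T$ of algebraic multiplicity at least $\rank B_z$.
\end{prop}

\begin{proof}
Let $1\le r\le\rank B_z$ be an integer. Choose $\xi_1,\dots,\xi_r$ and $\eta_1,\dots,\eta_r$ so that $\mathbf B_z$ is invertible, where $\mathbf B_w=(B_w(\xi_a,\eta_b))_{a,b}$ for $w\in\Sigma$.
Let $f_a^*$ and $f_b$ be given by Lemma~\ref{lemcoefficient}. For $j\in\mathbb Z$, let $\mathbf C_j$ be the matrix with entries $\int f_a^*\cdot\Gr(\gamma^jf_b)$.
There is $j_0>0$ such that
\begin{equation}\label{eqCj}
\mathbf C_j=\sum_{w\in\Sigma}(\tau w)^j\mathbf B_w\qquad\text{for }j\ge j_0,
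\end{equation}
with absolute convergence.

For a function $f$ on $X$, put $\hat f(s)=\sum_{j\in\mathbb Z}(e^{-s\psi}f)\circ\gamma^j$.
If $f\in L^2(X)$ is supported in a collar, then $\hat f$ is an entire function with values in $L^2(X_\gamma)$.
By Proposition~\ref{proplinearization}, the matrix $\mathbf R(s)$ with entries
$$\mathbf R_{ab}(s)=-\int_{X_\gamma}\hat f_a^*(-s)\cdot L_s^{-1}\hat f_b(s)$$
is meromorphic on $\mathbb C$. By Lemma~\ref{leminvertible}, it is holomorphic near $i\mathbb R$.

Let $u=\Gr f_b\in H^1(X)$.
By Plancherel's theorem, the series defining $\hat u(it)$ converges in $L^2([0,2\pi];\mathcal H)$.
From $-Lu=f_b$ we get $-L_{it}\hat u(it)=\hat f_b(it)$ for almost every $t$.
Unfolding the integral and using $\psi\circ\gamma=\psi+1$, we find that $t\mapsto\mathbf R(it)$ is $2\pi$-periodic, with Fourier series $\sum_j\mathbf C_je^{itj}$.
This function is analytic, so $\mathbf C_j$ decays exponentially. Thus, for some $\epsilon>0$,
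$$\mathbf R(s)=\sum_{j<j_0}\mathbf C_je^{sj}+\sum_{j\ge j_0}\mathbf C_je^{sj}\qquad\text{when }|\re s|<\epsilon.$$
The first sum is holomorphic on $\{\re s>-\epsilon\}$, and the second one on $\{\re s<\epsilon\}$.
By (\ref{eqCj}), when $\re s$ is very negative the second sum equals
$$\sum_{w\in\Sigma}\frac{(\tau we^s)^{j_0}}{1-\tau we^s}\,\mathbf B_w.$$
This series defines a meromorphic function on $\mathbb C$, which has a simple pole at $s_0$ with residue $-\mathbf B_z$.
Consequently $\re s_0\ge\epsilon$, and $\mathbf R$ also has a simple pole at $s_0$ with residue $-\mathbf B_z$.
Since $\mathbf B_z$ is invertible, $\det\mathbf R$ has a pole of order exactly $r$ at $s_0$.

Let $T'$ be the restriction of $T$ to its generalized eigenspace for $1/s_0$. Denote by $m$ the dimension of this space, which is finite and might a priori be zero.
By Proposition~\ref{proplinearization} and the Riesz decomposition, near $s_0$ we have
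$$\mathbf R(s)=\mathbf H_0(s)+\mathbf H_1(s)(I-sT')^{-1}\mathbf H_2(s),$$
with holomorphic matrices $\mathbf H_i$. So the function
$$(1-s/s_0)^m\det\mathbf R(s)=\det\begin{pmatrix}I-sT'&\mathbf H_2(s)\\-\mathbf H_1(s)&\mathbf H_0(s)\end{pmatrix}$$
is holomorphic at $s_0$. This forces $m\ge r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthmWeyl}]
Let $N\ge1$ be an integer, and let $z\in\Sigma$ satisfy $|z|\ge e^{-N}$.
The equation $e^{-s}=\tau z$ has at least $N$ solutions with $|s|\le CN$, where $C$ depends only on $\tau$ and $\Sigma$.
Different values of $z$ give different solutions.
By Proposition~\ref{propeigenvalues} and (\ref{eqWeyl}),
$$N\,(CN)^{-q}\sum_{|z|\ge e^{-N}}\rank B_z\le\|T\|_{S_q}^q.\qedhere$$
\end{proof}

\section{Patterson--Sullivan measures of Anosov groups}\label{AnosovSection}

\subsection{The highest weight module}\label{SSmodule}
We keep the notation of Section~\ref{SSAnosov}. On the open set $P^-P^+=P^-N^+$ of $G$, consider the analytic function
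$$\Phi(g)=\prod_{\alpha\in\theta}|e_\alpha^*(ge_\alpha)|^{-c_\alpha}.$$
It satisfies $\Phi(p^-gp^+)=\Phi(p^-)\Phi(g)\Phi(p^+)$ for $p^\pm\in P^\pm$, and it equals $1$ on $N^\pm$.
Let the enveloping algebra act by left-invariant differential operators, and set $M_\varphi=U(\mathfrak g_{\mathbb C})\Phi$.
This is a highest weight module of highest weight $-\varphi$.
Writing $U_N$ for the elements of degree at most $N$, its Gelfand--Kirillov dimension is the integer defined by
$$\dim U_N(\mathfrak g_{\mathbb C})\Phi\asymp N^{\Dim(\varphi)}.$$

We use exponential coordinates on $N^+$ and $N^-$.
For $u\in N^+$ and $v\in N^-$, each $e_\alpha^*(uve_\alpha)$ is a polynomial in $(u,v)$ which equals $1$ when $v=1$.
So the Taylor coefficients of $v\mapsto\Phi(uv)$ at $v=1$ are polynomials in $u$.
Let $\mathcal P_N$ be the complex span of the coefficients of order at most $N$.

\begin{lem}\label{lemGK}
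We have $\dim\mathcal P_N\asymp N^{\Dim(\varphi)}$.
If a non-elementary $\theta$-Anosov group has a Patterson--Sullivan measure for $\varphi$, then $\Dim(\varphi)\ge h^\vee-1$.
\end{lem}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $U_N(\mathfrak g_{\mathbb C})\Phi=U_N(\mathfrak n^-_{\mathbb C})\Phi$.
Every $F\in M_\varphi$ satisfies $F(p^-g)=\Phi(p^-)F(g)$, so it is determined by its restriction to $N^+$.
This restriction maps $U_N(\mathfrak n^-_{\mathbb C})\Phi$ onto $\mathcal P_N$, which proves the first assertion.

If $M_\varphi$ were finite-dimensional, then $-\varphi$ would be dominant, and so $D\le0$.
By Lemma~\ref{lemshadow}, the measures of the shadows would be bounded below. This is impossible, because spheres have unbounded cardinality and their shadows have bounded overlap.
So $M_\varphi$ is infinite-dimensional.
The associated variety of its annihilator is therefore a union of nilpotent orbits, not reduced to $\{0\}$.
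By Gabber's inequality \cite[Chapter~9]{KrauseLenagan}, this variety has dimension at most $2\Dim(\varphi)$.
On the other hand, every non-zero nilpotent orbit has dimension at least $2h^\vee-2$, see \cite{Wang}.
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm2}}
By Proposition~\ref{propdichotomy}, $A-D$ is bounded.
Let $q>\max\{n,p(\Gamma)\}$. Choose a continuous function $F$ on $\overline\Gamma$, non-constant on $\partial\Gamma$, with gradient in $\ell^q$.
By Benoist's theorem, there is a loxodromic $\gamma\in\Gamma$ with $F(\gamma_-)\ne F(\gamma_+)$.

Conjugating $\Gamma$ changes $D$ by a bounded function. So we may assume that $\gamma=ma$ as in Section~\ref{SSAnosov}.
Then $\zeta^+(\gamma_+)=P^+$ and $\zeta^-(\gamma_-)=P^-$. Moreover, $\mathrm{Ad}(\gamma)$ is diagonalizable on $\mathfrak n^-_{\mathbb C}$, with eigenvalues of modulus smaller than $1$.

By transversality, for $\xi\ne\gamma_+$ and $\eta\ne\gamma_-$ we can write
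$$\zeta^-(\xi)=u(\xi)^{-1}P^-,\qquad\zeta^+(\eta)=v(\eta)P^+,$$
with unique $u(\xi)\in N^+$ and $v(\eta)\in N^-$.
We have $u(\gamma_-)=v(\gamma_+)=1$ and $v(\gamma\eta)=\gamma v(\eta)\gamma^{-1}$.
By (\ref{eqTheta0}), $\Theta_\varphi(\xi,\eta)$ is the product of $\Phi(u(\xi)v(\eta))$, a function of $\xi$ and a function of $\eta$.
Since $\Phi=1$ on $N^\pm$, Proposition~\ref{propcrossratio} gives
$$B(\xi,\gamma^j\eta)=\Phi\big(u(\xi)\,\gamma^jv(\eta)\gamma^{-j}\big).$$

Expand $\Phi(uv)$ in its Taylor series in $v$, using complex linear coordinates that diagonalize $\mathrm{Ad}(\gamma)$.
Let $\Phi_z(u,v)$ be the sum of the terms that are multiplied by $z$ when $v$ is replaced by $\gamma v\gamma^{-1}$.
Each $\Phi_z$ is a polynomial. The values of $z$ that occur lie in the closed unit disc and accumulate only at $0$.
For fixed $u$, the Taylor series converges absolutely near $v=1$, and $\gamma^jv(\eta)\gamma^{-j}\to1$.
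So $B$ has an expansion, with
$$B_z(\xi,\eta)=\Phi_z(u(\xi),v(\eta)).$$

Write $\Phi_z=\sum_{i=1}^{r_z}p_{z,i}(u)\,p'_{z,i}(v)$ with two linearly independent families of polynomials.
Since $\Gamma$ is Zariski dense, so are its limit sets in $G/P^\pm$. Hence the points $u(\xi)$ are Zariski dense in $N^+$, and the points $v(\eta)$ are Zariski dense in $N^-$.
Both families therefore remain independent as functions of $\xi$ and $\eta$, and $\rank B_z=r_z$.

There is $C$ such that every monomial of degree at most $N$ in $v$ has multiplier $|z|\ge e^{-CN}$.
So $\mathcal P_N$ lies in the span of the $p_{z,i}$ with $|z|\ge e^{-CN}$. By Theorem~\ref{mainthmWeyl},
$$\dim\mathcal P_N\le\sum_{|z|\ge e^{-CN}}\rank B_z=O(N^{q-1}).$$
Lemma~\ref{lemGK} now gives $h^\vee-1\le\Dim(\varphi)\le q-1$. We conclude by letting $q$ decrease to $\max\{n,p(\Gamma)\}$. \qed

\subsection{Proof of Theorem~\ref{mainthm3}}
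We first record a bound on $p(\Gamma)$.

\begin{lem}\label{lemp}
If $\Gamma$ is a non-elementary convex cocompact group of isometries of $\mathbb H^k$ with critical exponent $\delta$, then $p(\Gamma)\le\max\{1,\delta\}$.
\end{lem}

\begin{proof}
In the ball model, let $F(g)$ be a Euclidean coordinate of $g\cdot0$ which is not constant on the limit set.
It extends continuously to $\overline\Gamma$, and $|F(gs)-F(g)|\le Ce^{-d(0,g\cdot0)}$. So its gradient is in $\ell^q$ for every $q>\delta$.
\end{proof}

Thus $p(\Gamma)\le k-1$ if $M$ is homotopy equivalent to a closed real hyperbolic manifold.
For $k\le3$ this is always the case, by uniformization and geometrization, because $M$ is aspherical and $\Gamma$ is hyperbolic.

By Benoist \cite{Benoist04}, see also \cite{DGK}, the hypersurface $\partial\Omega$ is $C^1$ and $\Gamma$ is $\theta$-Anosov, where $\theta$ consists of the first and last simple roots. The boundary maps identify $\partial\Gamma$ with $\partial\Omega$, endowed with its tangent hyperplanes.
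If $\Omega$ is not an ellipsoid, then $\Gamma$ is Zariski dense in $\mathrm{SL}_{k+1}(\mathbb R)$, see \cite{Benoist00}.

The Hilbert distance satisfies $d_\Omega(o,go)=\frac12(\log\|g\|+\log\|g^{-1}\|)+O(1)$, see \cite[Section~10]{DGK}.
So its Patterson--Sullivan measure is $D$-conformal for a multiple $D$ of $\log\|g\|+\log\|g^{-1}\|$.

Next, let $\eta\in\partial\Omega$ be represented by a unit vector $v$, and let its tangent hyperplane be the kernel of a unit form $\ell$.
At $\eta$, an element $g$ multiplies the volume of $\mathbb{RP}^k$ by $\|gv\|^{-k-1}$, and normal distances by $\|gv\|^{-1}\|\ell\circ g^{-1}\|^{-1}$.
Its Jacobian along $\partial\Omega$ is thus $\|gv\|^{-k}\|\ell\circ g^{-1}\|$.
So the normalized Lebesgue measure is $D$-conformal for $D(g)=k\log\|g\|-\log\|g^{-1}\|$.

Both measures are therefore Patterson--Sullivan measures in the sense of Theorem~\ref{mainthm2}.
The diffusion has dimension $k$, and $\max\{k,p(\Gamma)\}<k+1=h^\vee$. So its harmonic measure is singular with respect to both. \qed

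\section{Real hyperbolic space: proof of Theorem~\ref{mainthm1}}\label{KleinianSection}

\subsection{The dimension drop}
Let $G=\SO(k,1)$ and $m=k-1$. Convex cocompact subgroups of $G$ are Anosov.
We use the standard representation, for which $\log\|g\|=d(0,g\cdot0)$.
The Patterson--Sullivan measure is then $D$-conformal for $D(g)=\delta\,d(0,g\cdot0)$. Let $\varphi$ be the corresponding linear form.
In suitable linear coordinates $N^\pm\simeq\mathbb R^m$,
$$\Phi(uv)=\big(1-2\langle u,v\rangle+|u|^2|v|^2\big)^{-\delta}=|u|^{-2\delta}\,\Big|v-\frac u{|u|^2}\Big|^{-2\delta}.$$

\begin{lem}\label{lemKleinian}
We have $\Dim(\varphi)=k-2$ if $\delta$ is exceptional, and $\Dim(\varphi)=k-1$ otherwise.
\end{lem}

\begin{proof}
Write $(a)_i=a(a+1)\cdots(a+i-1)$, and let $h$ be a harmonic homogeneous polynomial of degree $l$ on $\mathbb R^m$.
We use the classical identities
$$\Delta|x|^{-2a}=4a\big(a-\tfrac{m-2}2\big)|x|^{-2a-2},\qquad h(\partial)|x|^{-2a}=(-2)^l(a)_l\,h(x)|x|^{-2a-2l}.$$
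For $P(x)=|x|^{2i}h(x)$, they give
$$P(\partial_v)\Phi(uv)\big|_{v=0}=2^{2i+l}\,(\delta)_{i+l}\,\big(\delta-\tfrac{k-3}2\big)_i\,P(u).$$
The polynomials $P$ of this form span all polynomials, and $\delta>0$.
If $\delta$ is not exceptional, no coefficient vanishes. Then $\mathcal P_N$ consists of all polynomials of degree at most $N$, and $\dim\mathcal P_N\asymp N^m$.
If $\delta$ is exceptional, the coefficient is non-zero exactly when $i\le\frac{k-3}2-\delta$, and $\dim\mathcal P_N\asymp N^{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
By Lemma~\ref{lemp}, $p(\Gamma)\le k-1$. If $\delta$ is exceptional, then $k\ge4$ and $p(\Gamma)\le\max\{1,\frac{k-3}2\}<k-1$.
In both cases, Lemma~\ref{lemKleinian} and the assumption on $n$ give $\max\{n,p(\Gamma)\}<\Dim(\varphi)+1$.
By Theorem~\ref{mainthm2}, $\nu$ is singular with respect to the Patterson--Sullivan measure.

Let $\epsilon$, $\xi$ and $(g_j)$ be as in Proposition~\ref{propdichotomy}, and set $d_j=d(0,g_j\cdot0)$. We have $d_j\le C_0j$, with $C_0$ depending only on $S$.
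The shadow $\Pi(g_j,R)$ lies in the spherical ball $\mathcal B_j$ of center $\xi$ and radius $Ce^{-d_j}$. By Lemma~\ref{lemshadow}, for large $j$,
$$\nu(\mathcal B_j)\ge ce^{-A(g_j)}\ge ce^{-(\delta-\epsilon/C_0)d_j}.$$
So the lower local dimension of $\nu$ is at most $\delta-\epsilon/C_0$ almost everywhere.
Since $Hdim(\nu)$ is the essential supremum of the lower local dimensions, we get $Hdim(\nu)<\delta$.
\end{proof}

\subsection{An exceptional exponent}
The metric used below is due to Nayatani \cite{Nayatani}.

\begin{prop}\label{propNayatani}
Let $k\ge4$, and let $\Gamma<\SO(k,1)$ be torsion-free and convex cocompact, with $\delta=\frac{k-3}2$.
Then there is a $\Gamma$-process of dimension $k-1$ whose harmonic measure is equivalent to the Patterson--Sullivan measure.
\end{prop}

\begin{proof}
View the limit set $\Lambda$ as a compact subset of $\mathbb R^m\subset\mathbb S^m$, and let $X=\mathbb S^m\setminus\Lambda$.
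This manifold is connected, because $\delta<m-1$, and $\Gamma$ acts on it freely, properly and cocompactly.
Let $\sigma$ be the Patterson--Sullivan measure, normalized to be conformal for the Euclidean metric, and set
$$u(x)=\int|x-\xi|^{-2\delta}d\sigma(\xi).$$
The identity $|gx-g\xi|^2=|g'(x)||g'(\xi)||x-\xi|^2$ gives $u(gx)=|g'(x)|^{-\delta}u(x)$.
So the metric $u^{2/\delta}|dx|^2$ is $\Gamma$-invariant and extends smoothly to $\infty$. By cocompactness, $u(x)\to\infty$ as $x\to\Lambda$.

Since $2\delta=m-2$, the function $u$ is harmonic for the Euclidean metric. The Laplacian of the new metric is therefore $w\mapsto u^{-1-2/\delta}\Delta_{\mathbb R^m}(uw)$.
Hence, for every continuous function $f$ on $\Lambda$, the bounded function
$$x\mapsto\frac1{u(x)}\int f(\xi)\,|x-\xi|^{-2\delta}d\sigma(\xi)$$
is harmonic for the new metric.
It tends to $f(\xi)$ as $x\to\xi\in\Lambda$, because $u(x)\to\infty$.
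So it is the expectation of $f$ at the limit point of the Brownian motion started at $x$.
The harmonic measure seen from $x$ is thus $u(x)^{-1}|x-\xi|^{-2\delta}d\sigma(\xi)$.
\end{proof}

Zariski dense groups of this kind exist. For example, by continuity of the critical exponent, there are Zariski dense Schottky subgroups of $\SO(4,1)$ with $\delta=\frac12$.

\end{document}
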